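\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Galois extensions via Frobenius classes]
{Recovering Galois extensions from corrupted Frobenius classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a finite Galois extension of $\mathbb F_q(x)$ of geometric degree $n$ and genus $g$. Suppose we are given the values of a class function on the Frobenius classes of the points of $\mathbb F_q$, and up to $\eps q/n^3$ of these values are wrong. We prove that if $n(g+n)\le\eps\sqrt q$ then the errors can be corrected, and an equation of the covering cut out by the class function can be found, in deterministic time $q^{O(1)}$. Here $\eps$ and the exponent are absolute constants. The Galois group, the characteristic and the ramification are arbitrary, and the order $\sqrt q$ in the bound for the genus is best possible. This makes Bauer's theorem a polynomial time algorithm over rational function fields, and extends to all Galois extensions the algorithms found by Kopparty for quadratic and Artin--Schreier extensions. We apply it to Galois representations modulo $\ell$, to families of elliptic curves and to value sets of polynomials.
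\end{abstract}
\maketitle

\section*{Introduction}

Throughout, $k$ is a field with $q$ elements, $\bar k$ is its algebraic closure and $K=k(x)$. We call an algorithm \emph{polynomial} if it is deterministic and its running time is bounded by a fixed polynomial in $q$ and the length of the input.

\subsection{Motivation}
By a theorem of Bauer, a Galois extension of a global field is determined by its completely split primes, cf.\,\cite[VII.13]{Ne} for number fields. Likewise, a semisimple Galois representation is determined by the characteristic polynomials of Frobenius elements. Over $K$ the Weil bound makes such statements effective and stable. If the genus is small compared with $\sqrt q$ then the places of degree one suffice, and a small proportion of wrong data does no harm.

These are statements of uniqueness. They allow one to test a candidate for the extension, but do not say how to find it. The passage from an equation to its Frobenius classes is well understood, cf.\,\cite{DD}. Our subject is the inverse problem.
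\medskip

{\sc Question.} Can an equation of a Galois extension of $K$ be found in polynomial time from the Frobenius classes of the points $a\in k$, some of which are reported incorrectly?

\subsubsection{Abelian case}
For the field $K(\sqrt f)$ the data are the quadratic residue symbols of the values $f(a)$. A search through all $f$ takes about $q^{\deg f}$ steps, cf.\,\cite{RS}; for higher power residues cf.\,\cite{IKS}. The first polynomial algorithm, with or without errors, is due to Kopparty \cite{Ko}. It works for $\deg f=o(\sqrt q)$ and tolerates a constant proportion of errors. He also treated Artin--Schreier extensions in characteristic $2$, i.e.\ the decoding of dual BCH codes, and described the modifications for $m$-th power residues and for other small characteristics.

Kopparty's method combines the Berlekamp--Welch decoder \cite{WB} with Stepanov's auxiliary polynomials \cite{St}. Two of his ideas are used below. The first is a linear system in which the derivatives of a polynomial of large degree are matched on $k$ with polynomials of small degree. The second is an error locator which vanishes to a high order.

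\subsubsection{Non-abelian case}
In the above cases the group and the shape of the equation are known in advance, and the data are the values of an explicit polynomial such as $f^{(q-1)/2}$. None of this is available in general. We know of no earlier polynomial algorithm even for extensions with group $S_3$ and no errors.

A related problem is to compute the Galois representation attached to an automorphic form. For modular forms of level one this was done in \cite{CE} with the help of Jacobians of modular curves. Over $K$, representations are attached to cusp forms on $\mathrm{GL}_r$ in \cite{La}. We shall see that the coverings cut out by their geometrically irreducible reductions can be computed from the Hecke eigenvalues alone.

\subsection{The content of the paper}
We answer the above question in the affirmative. The precise statement is Theorem \ref{T1.1}. The algorithm is told neither the Galois group nor the meaning of the labels in its input. It needs only a bound for the degree. The proof goes as follows.
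\medskip

a) Let $Y\to\mathbb P^1$ be the unknown covering. On the surface $Y\times Y$ we consider the diagonal and the graphs of all twists of the Frobenius map, as in Bombieri's form of Stepanov's method \cite{Bo}. A point of the diagonal over an unramified $a\in k$ lies on exactly one of these graphs, and this graph gives the Frobenius class of $a$.
\medskip

b) The deformation $x\mapsto x+h$ lifts to $Y$, with poles bounded by the ramification. Modulo $h^q$ it does not move $q$-th powers. So, at the above points, the expansion of a function along the diagonal agrees with its expansion along a Frobenius graph, cf.\,Sect.\,\ref{S2}.
\medskip

c) We attach to the input a linear system over $k$ and use b) to show that it has a non-zero solution. The main step is Proposition \ref{P3.2}. It says that \emph{every} non-zero solution is the expansion of a rational function $z$ on $Y\times Y$ which has small degree in the second variable.
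\medskip

d) The minimal polynomial of $z$ is then found from a second linear system, this time over $K$. Its specialisations are equations of the twists of $Y$ over $k$. They give the partition of $k$ into Frobenius classes, and a majority vote in each class removes the errors, cf.\,Sect.\,\ref{S4}.
\medskip

Applications are collected in Sect.\,\ref{S5}. From the theory of curves we need only the Riemann--Roch theorem, the Hurwitz formula and the Weil bound, cf.\,\cite{Sti}.

\section{Curve $Y$ and its Frobenius twists}\label{S1}

\subsection{The coset $\Sigma$}
Let $L$ be a finite Galois extension of $K$. Its field of constants may be larger than $k$. Set $\bar L=L\bar k$, $G=\Gal(\bar L/\bar k(x))$ and $n=|G|$. Let $Y$ be the smooth projective curve over $\bar k$ with function field $\bar L$, and let $g$ be its genus. The group $G$ acts on $Y$ so that $(\tau f)(y)=f(\tau^{-1}y)$.

Denote by $\Sigma$ the set of elements of $\Gal(\bar L/K)$ which act on $\bar k$ by raising to the $q$-th power. It is a coset of $G$. Its elements are conjugate in $\Gal(\bar L/K)$ if and only if they are conjugate under $G$. For $\sigma\in\Sigma$, define a $\bar k$-morphism $F_\sigma:Y\to Y$ by
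\begin{equation}\label{E1.1}
f\circ F_\sigma=(\sigma^{-1}f)^q,\qquad f\in\bar L .
\end{equation}
It is bijective on points, $x\circ F_\sigma=x^q$, and $F_{\tau\sigma\tau'}=\tau F_\sigma\tau'$ for $\tau,\tau'\in G$.

The fixed field $L_\sigma$ of $\sigma$ has degree $n$ over $K$, its field of constants is $k$, and $L_\sigma\bar k=\bar L$. Its places of degree one correspond to the fixed points of $F_\sigma$.

Suppose that $a\in k$ is unramified in $L$ and $y\in Y$ lies over $a$. The points $F_\sigma(y)$, $\sigma\in\Sigma$, are the $n$ distinct points over $a$. So there is a unique $\sigma_y\in\Sigma$ with $F_{\sigma_y}(y)=y$. As $y$ runs over the fibre, the elements $\sigma_y$ form a conjugacy class $\Fr_a$. Its image in $\Gal(L/K)$ is the usual Frobenius class.

\subsection{Statement of the main result}

\begin{definition}
A \emph{colouring} is a function $\varphi$ from $\Sigma$ to some set $\Lambda$ which is constant on conjugacy classes. It is \emph{faithful} if the group
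$$G_\varphi=\{\tau\in G\ |\ \varphi(\tau\sigma)=\varphi(\sigma)\text{ for all }\sigma\in\Sigma\}$$
is trivial. A \emph{table} is any function $w:k\to\Lambda$. An \emph{error} of $w$ is an unramified $a\in k$ such that $w(a)\ne\varphi(\Fr_a)$.
\end{definition}

\begin{Thm}\label{T1.1}
Let $\eps=2^{-14}$. There is a polynomial algorithm, whose input is the field $k$, a table $w$ and an integer $N$, with the following property. Suppose that $L$ and $\varphi$ are such that
$$n\le N,\qquad N^2(1+g/n)\le\eps\sqrt q,$$
and $w$ has at most $\eps q/N^3$ errors. Then:

{\rm a)} the algorithm returns a table which is equal to $\varphi(\Fr_a)$ at every unramified $a\in k$;

{\rm b)} if $\varphi$ is faithful, it also returns the set of unramified $a\in k$ and its partition according to the classes $\Fr_a$. Every conjugacy class in $\Sigma$ occurs. For each part it returns a polynomial in $k[x,Z]$ which defines the field $L_\sigma$, $\sigma\in\Fr_a$, over $K$.
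\end{Thm}

\begin{remark}
The order $\sqrt q$ cannot be increased. If $q$ is an odd square then all values of $f=x^{\sqrt q}+x$ on $k$ are squares. So the field $K(\sqrt f)$, of genus $(\sqrt q-1)/2$, gives the same table as $K$. We do not claim that $\eps$ or the powers of $N$ are optimal. The running time is polynomial in the size of the table, and not in $\log q$.
\end{remark}

The proof occupies the rest of this section and Sects.\,\ref{S2}--\ref{S4}.

\subsection{Parameters $\kappa$, $s$, $c$ and $M$}\label{S1.3}
The following integers depend only on $q$ and $N$:
$$\kappa=\left\lfloor\frac{3\eps\sqrt q}{N^2}\right\rfloor,\qquad
s=\left\lfloor\frac q{128N}\right\rfloor,\qquad c=128N\kappa,\qquad M=16N^2c .$$
The assumptions give $\sqrt q\ge2^{14}N^2$ and $\kappa\ge2+g/n$. In particular, $s\ge q/(256N)$. Since $M\kappa=2^{11}N^3\kappa^2\le9\cdot2^{-17}q/N$, we have
\begin{equation}\label{E1.2}
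\kappa\le c\le M\le M\kappa\le s/32 .
\end{equation}

Let $R$ be the different of $x:Y\to\mathbb P^1$. Its degree is $2g-2+2n$, and each ramified fibre contributes at least $n/2$ to it. So there are fewer than $4(1+g/n)$ ramified fibres. Let $\cB\subset k$ consist of the ramified points and the errors. Then
\begin{equation}\label{E1.3}
|\cB|\le 2\eps q/N^3\le s/(16N^2).
\end{equation}

The group $G_\varphi$ is normal in $\Gal(\bar L/K)$, and $\varphi$ descends to a faithful colouring for the field $L^{G_\varphi}$. We replace $L$ by this field and keep the set $\cB$. This does not increase $n$ or, by the Hurwitz formula, $(g-1)/n$. Therefore we may assume from now on that:

--- $\varphi$ is faithful, $n\le N$ and $g+n\le n\kappa$;

--- each $a\in k\setminus\cB$ is unramified and satisfies $w(a)=\varphi(\Fr_a)$.

In particular, $\deg R\le 2n\kappa$.

\begin{Lem}\label{L1.2}
For any $\sigma\in\Sigma$, there are at least $64s$ unramified $a\in k$ such that $\sigma\in\Fr_a$.
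\end{Lem}

\begin{proof}
By the Weil bound for $L_\sigma$, the map $F_\sigma$ has at least $q-2g\sqrt q$ fixed points. They lie over $\mathbb P^1(k)$, and a fibre contains at most $n$ of them. After discarding $\infty$ and the ramified fibres we are left with at least
$$q/N-2\kappa\sqrt q-4\kappa-1\ge q/N-21\eps q/N^2\ge q/(2N)\ge 64s$$
fibres.
\end{proof}

By this lemma and \eqref{E1.3}, every value of $\varphi$ occurs in $w$. The table takes at most $q$ values, and the algorithm relabels them by distinct elements of $k$. So we may also assume that $\Lambda=k$.

\section{Deformation $x\mapsto x+h$}\label{S2}

Let $D$ be the divisor of poles of $x$ on $Y$. For $m\ge0$, set $\cL(m)=H^0(Y,mD)$, and let $\cO$ be the union of these spaces. By the Riemann--Roch theorem,
\begin{equation}\label{E2.1}
n(m-\kappa)\le\dim\cL(m)\le n(m+1).
\end{equation}
The $G$-invariants of $\cL(m)$ are the polynomials in $x$ of degree $\le m$. All tensor products below are taken over $\bar k$.

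\subsection{The map $\Theta$}
Since $\bar L$ is separable over $\bar k(x)$, there is a unique homomorphism of $\bar k$-algebras $\Theta:\bar L\to\bar L[[h]]$ such that $\Theta(x)=x+h$ and $\Theta(f)\equiv f\bmod h$. Write $\Theta(f)=\sum_jf^{[j]}h^j$; the $f^{[j]}$ are the Hasse derivatives of $f$. By uniqueness, $\Theta$ commutes with $\Gal(\bar L/K)$.

The next lemma holds for wild as well as for tame ramification.

\begin{Lem}\label{L2.1}
If $m,i\ge0$ and $f\in H^0(Y,mD-iR)$ then
$$f^{[j]}\in H^0(Y,mD+(2j-i)R).$$
\end{Lem}

\begin{proof}
Let $t$ be a uniformiser at $y\in Y$, let $O=\bar k[[t]]$ and let $\delta$ be the multiplicity of $y$ in $R$. Expand $x-x(y)$, or $1/x$ if $x(y)=\infty$, as a series $\rho(t)\in O$. Then $\rho'(t)$ has order $\delta$, and $\Theta(\rho)=\rho+h\theta$ with $\theta\in O[[h]]$.

Put $h=t^{2\delta}h_1$ and consider the equation $\rho(t+t^\delta e)=\rho(t)+h\theta$ for $e$. After division by $t^{2\delta}$ it reads
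$$ue+e^2v(e)=h_1\theta,\qquad u\in O^\times,\quad v\in O[[e]].$$
So it has a solution $e\in h_1O[[h_1]]$. By the uniqueness of $\Theta$, the substitution $t\mapsto t+t^\delta e$ induces $\Theta$ on $\bar L$. This substitution maps $O$ to $O[[h_1]]$ and $t^\delta$ to $t^\delta O[[h_1]]$. If $x(y)=\infty$ then also $\Theta(x)\in xO[[h_1]]$. Therefore $\Theta(f)\in x^mt^{i\delta}O[[h_1]]$, where the factor $x^m$ is omitted if $x(y)\ne\infty$. This is the required estimate at $y$.
\end{proof}

\subsection{Restrictions to Frobenius graphs}
We regard $\xi=\sum_if_i\otimes f_i'\in\cO\otimes\cO$ as a function $\xi(y,y')$ on $Y\times Y$. Set
$$\xi|_\sigma=\sum_if_i\cdot(f'_i\circ F_\sigma),\qquad
\xi^\sharp=\sum_i\Theta(f_i)f_i',\qquad \xi^\flat=\sum_if_i\,\Theta(f_i').$$
Thus $\xi|_\sigma$ is the restriction of $\xi$ to the graph of $F_\sigma$. If $\xi\in\cL(u)\otimes\cL(m)$ then $\xi|_\sigma\in\cL(u+mq)$. A series in $h$ is evaluated at a point of $Y$ coefficient by coefficient.

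\begin{Lem}\label{L2.2}
{\rm a)} If $y$ lies over an unramified $a\in k$ and $\sigma=\sigma_y$ then
$$\Theta(\xi|_\sigma)(y)\equiv\xi^\sharp(y)\bmod h^q .$$

{\rm b)} If $0\ne\xi\in\cL(u)\otimes\cO$ then $\xi|_\sigma=0$ for at most $nu/q$ elements $\sigma\in\Sigma$.
\end{Lem}

\begin{proof}
a) By \eqref{E1.1}, $f'_i\circ F_\sigma$ is a $q$-th power, so $\Theta$ fixes it modulo $h^q$. Its value at $y$ is $f_i'(y)$.

b) Choose $y'$ outside $D$ and $R$ such that the function $\xi(\,\cdot\,,y')\in\cL(u)$ is non-zero. The $n$ points $y_\sigma=F_\sigma^{-1}(y')$ are distinct, because $y'$ has trivial stabiliser in $G$. The functions $f_i'\circ F_\sigma-f'_i(y')$ are $q$-th powers and vanish at $y_\sigma$. So, if $\xi|_\sigma=0$ then $\xi(\,\cdot\,,y')$ has a zero of order $\ge q$ at $y_\sigma$. But this function has at most $nu$ zeros.
\end{proof}

\subsection{The field $\cF$}
Let $\cF$ be the function field of $Y\times Y$. Denote by $\Omega\subset\cF$ the first copy of $\bar L$, and write $x=x\otimes1$, $x'=1\otimes x$. Then $\cF$ is a function field in one variable over $\Omega$. The diagonal is a place of degree one of $\cF/\Omega$ with uniformiser $h=x'-x$, and $\xi^\flat$ is the expansion of $\xi$ at this place. An element of $\Omega\otimes\cL(m)$ has at most $nm$ poles. Therefore
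\begin{equation}\label{E2.2}
\xi\in\Omega\otimes\cL(m),\quad \xi^\flat\equiv0\bmod h^{nm+1}\quad\Longrightarrow\quad\xi=0 .
\end{equation}

The two expansions determine each other. Let $\iota$ be the continuous endomorphism of $\bar L[[h]]$ which acts on $\bar L$ by $\Theta$ and sends $h$ to $-h$. Then $\iota\Theta$ fixes $\bar k(x)$ and is the identity modulo $h$. So it is the identity on $\bar L$, and
\begin{equation}\label{E2.3}
\iota(\xi^\sharp)=\xi^\flat .
\end{equation}

\section{Linear system attached to the table}\label{S3}

The unknowns are polynomials $H,U_0,\dots,U_{M-1}\in k[x]$ with
$$\deg H\le3cq,\qquad\deg U_j\le q-32s .$$
Set $U(x,h)=\sum_{j<M}U_j(x)h^j$. The equations are
\begin{equation}\label{E3.1}
w(a)H(a+h)\equiv U(a,h)\bmod h^M\qquad\text{for all }a\in k .
\end{equation}
This is a homogeneous linear system over $k$. Since $\deg U_j<q$, any non-zero solution has $H\ne0$.

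\subsection{Existence of solutions}

\begin{Prop}\label{P3.1}
The system \eqref{E3.1} has a non-zero solution.
\end{Prop}

\begin{proof}
It is enough to find a solution over $\bar k$.
\medskip

$\bullet$ {\it An auxiliary function.} Let $u=q-64s$. We look for $\xi\in\cL(u)\otimes\cL(c)$ and $H_0\in\cL(u+cq)$ such that
$$\xi|_\sigma=\varphi(\sigma)H_0\qquad\text{for all }\sigma\in\Sigma .$$
These are $n$ linear equations with values in $\cL(u+cq)$. By \eqref{E2.1}, a non-zero pair $(\xi,H_0)$ exists if
$$(u-\kappa)(c-\kappa)>(1-1/n)(c+1)q .$$
This holds, since the left side is at least $cq(1-\frac{66}{128N})$ and the right side is at most $cq(1-\frac{127}{128N})$. As $u<q$, Lemma \ref{L2.2}b) shows that $H_0\ne0$.
\medskip

$\bullet$ {\it Descent to the line.} Let $m_0=(4M+2)\kappa$. The divisor $m_0D-2MR$ has degree at least $2g+2n$. So its sections take arbitrary values on any unramified fibre over a finite point. In particular, there is a section $\vartheta$ such that $H_1=\Tr(\vartheta H_0)\ne0$, where $\Tr$ is the trace from $\bar L$ to $\bar k(x)$. This is a polynomial of degree at most $m_0+u+cq$.

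Let $U^{(1)}(x,h)$ be the trace of $((\vartheta\otimes1)\xi)^\sharp$, truncated modulo $h^M$. By Lemma \ref{L2.1}, its coefficients are polynomials in $x$ of degree at most $m_0+u+c$. Let $a\notin\cB$. Apply Lemma \ref{L2.2}a) to $(\vartheta\otimes1)\xi$ and sum over all $y$ lying over $a$. Since $\varphi(\sigma_y)=w(a)$ for each such $y$, we obtain
$$w(a)H_1(a+h)\equiv U^{(1)}(a,h)\bmod h^M .$$

$\bullet$ {\it The error locator.} By \eqref{E1.3}, $|\cB|M\le sc$. So there is a non-zero $E\in k[x,x']$, of degree $\le s$ in $x$ and $\le c$ in $x'$, such that $E(a+h,a)\equiv0\bmod h^M$ for all $a\in\cB$. Set
$$H=E(x,x^q)H_1,\qquad U\equiv E(x+h,x)\,U^{(1)}\bmod h^M .$$
Then $H\ne0$, because $s<q$. For $a\in k$ we have $(a+h)^q\equiv a\bmod h^M$. So \eqref{E3.1} holds for $a\notin\cB$, and for $a\in\cB$ both its sides vanish. Finally, by \eqref{E1.2},
$$\deg H\le m_0+u+s+2cq\le3cq,\qquad \deg U_j\le m_0+u+s+2c\le q-32s .$$
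\end{proof}

\subsection{Structure of an arbitrary solution}
The algorithm cannot single out the solution constructed above. So fix any non-zero solution $(H,U)$ of \eqref{E3.1} over $k$, and set
$$V=\iota(U)=\sum_{j<M}U_j(x+h)(-h)^j\in k[x,h].$$

\begin{Prop}\label{P3.2}
There are $A\in\cO\otimes\cL(c)$ and $B\in\cO\otimes\cL(4c)$ such that:

{\rm a)} $A|_\sigma\ne0$ and $B|_\sigma=\varphi(\sigma)H\cdot A|_\sigma$ for all $\sigma\in\Sigma$;

{\rm b)} $B^\flat\equiv A^\flat V\bmod h^M$.
\end{Prop}

\begin{proof}
a) We look for
$$A\in\cL(16s)\otimes\cL(c),\qquad B\in\cL(q-s)\otimes\cL(4c).$$
The $n$ equations $B|_\sigma=\varphi(\sigma)H\cdot A|_\sigma$ take values in $\cL(q-s+4cq)$. By \eqref{E2.1}, they have a non-zero solution if
$$(16s-\kappa)(c-\kappa)+(q-s-\kappa)(4c-\kappa)>(4c+1)q .$$
For this it is sufficient that
$$(16s-\kappa)(c-\kappa)>4c(s+\kappa)+(\kappa+1)q .$$
Here the left side exceeds $14cs$. The right side is at most $12cs$, because $\kappa q=cq/(128N)\le2cs$.

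If $A=0$ then $B$ vanishes on all $n$ graphs, and $B=0$ by Lemma \ref{L2.2}b). So $A\ne0$. Since $16sn<q$, the same lemma shows that no $A|_\sigma$ vanishes.

b) For $j<M$, let $W_j$ be the coefficient of $h^j$ in $B^\sharp-A^\sharp U$. By Lemma \ref{L2.1},
$$W_j\in H^0\bigl(Y,(q-s+4c)D+2MR\bigr).$$
By \eqref{E1.2}, the degree of this divisor is at most
$$n(q-s+4c+4M\kappa)\le n(q-3s/4).$$
Suppose that $y$ lies over $a\in k\setminus\cB$ and $\sigma=\sigma_y$. Then $\varphi(\sigma)=w(a)$. By Lemma \ref{L2.2}a), part a) and \eqref{E3.1}, we have modulo $h^M$
$$B^\sharp(y)\equiv\Theta(B|_\sigma)(y)=w(a)H(a+h)\,\Theta(A|_\sigma)(y)\equiv U(a,h)A^\sharp(y).$$
So $W_j$ has at least $n(q-|\cB|)\ge n(q-s/16)$ zeros, and $W_j=0$. Thus $B^\sharp\equiv A^\sharp U\bmod h^M$. Now apply $\iota$ and use \eqref{E2.3}.
\end{proof}

\section{Recovering the fields $L_\sigma$}\label{S4}

\subsection{The function $z$}
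Set $z=B/A\in\cF$. For $\xi\in\cF$ and $\tau\in G$, write $\xi^\tau(y,y')=\xi(y,\tau y')$. The group $\Gal(\bar L/K)$ also acts on $\cF$ diagonally, i.e.\ on both factors at once.

\begin{Lem}\label{L4.1}
{\rm a)} The $n$ functions $z^\tau$, $\tau\in G$, are distinct.

{\rm b)} The function $z$ is fixed by the diagonal action of $\Gal(\bar L/K)$.
\end{Lem}

\begin{proof}
a) By Proposition \ref{P3.2}a), the restriction of $z^\tau$ to the graph of $F_\sigma$ is defined and equals $\varphi(\tau\sigma)H$. Since $H\ne0$, the equality $z^\tau=z$ implies that $\tau\in G_\varphi=\{1\}$.

b) Let $\gamma\in\Gal(\bar L/K)$. It commutes with $\xi\mapsto\xi^\flat$ and fixes $V$. So the pair $(\gamma A,\gamma B)$ also satisfies Proposition \ref{P3.2}b). Hence the element $A\cdot\gamma B-B\cdot\gamma A$ of $\Omega\otimes\cL(5c)$ has expansion divisible by $h^M$. Since $M>5cn$, it is zero by \eqref{E2.2}.
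\end{proof}

\subsection{The polynomial $P$}
For $0\le d\le N$, consider the polynomials $Q\in K[x',Z]$ such that
\begin{equation}\label{E4.1}
\deg_{x'}Q\le4cN,\qquad\deg_ZQ\le d,\qquad Q(x+h,V)\equiv0\bmod h^M .
\end{equation}
This is a homogeneous linear system over $K$, and it is known to the algorithm.

\begin{Prop}\label{P4.2}
The least $d$ for which \eqref{E4.1} has a non-zero solution is $n$. For $d=n$, the roots of any non-zero solution are the $z^\tau$, $\tau\in G$.
\end{Prop}

\begin{proof}
The coefficients of $Q_0=\prod_{\tau\in G}(A^\tau Z-B^\tau)$ lie in $\Omega\otimes\cL(4cn)^G$. So $Q_0$ is a non-zero element of $\Omega[x',Z]$, of degree $\le4cn$ in $x'$ and $n$ in $Z$. By Proposition \ref{P3.2}b), $Q_0(x+h,V)\equiv0\bmod h^M$. Thus, for $d=n$, the system \eqref{E4.1} has a non-zero solution over $\Omega$, and therefore over $K$.

Conversely, let $Q$ be a solution for some $d\le N$. Then $A^NQ(x',B/A)$ lies in $\Omega\otimes\cL(8cN)$. By Proposition \ref{P3.2}b), its expansion is congruent to $(A^\flat)^NQ(x+h,V)\equiv0$ modulo $h^M$. Since $M>8cN^2$, \eqref{E2.2} gives $Q(x',z)=0$. Then all $z^\tau$ are roots of $Q$, and they are distinct by Lemma \ref{L4.1}a).
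\end{proof}

Take a non-zero solution for $d=n$ and clear the denominators. We obtain $P(x,x',Z)\in k[x,x',Z]$. Let $\Delta(x,x')\ne0$ be the product of its leading coefficient and its discriminant with respect to $Z$.

\begin{definition}
A point $a\in k$ is \emph{regular} if the polynomial $\Delta(x,a)$ is non-zero.
\end{definition}

Since $\deg_{x'}\Delta\le(2n-1)\cdot4cN<M$, fewer than $M$ points are not regular.

\begin{Prop}\label{P4.3}
Let $a\in k$ be regular. Then:

{\rm a)} $a$ is unramified, and $K[Z]/(P(x,a,Z))\simeq L_\sigma$ for $\sigma\in\Fr_a$;

{\rm b)} for $b\in k$, the polynomial $P(x,a,Z)$ has a root in $k((x-b))$ if and only if $b$ is unramified and $\Fr_b=\Fr_a$.
\end{Prop}

\begin{proof}
a) Let $y_0\in Y$ lie over $a$. The leading coefficient of $P$ is a unit in the local ring of the curve $Y\times\{y_0\}$. So all $z^\tau$ belong to this ring. Their restrictions $z_\tau=z(\,\cdot\,,\tau y_0)\in\bar L$ are the roots of $P(x,a,Z)$, and these roots are distinct. Therefore the points $\tau y_0$ are distinct, i.e.\ $a$ is unramified.

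By Lemma \ref{L4.1}b), $z(\tau^{-1}y,y_0)=z(y,\tau y_0)$, i.e.\ $\tau z_1=z_\tau$. So $z_1$ has degree $n$ over $\bar k(x)$.

Let $\sigma=\sigma_{y_0}$. By \eqref{E1.1}, $(\sigma f')(y_0)=f'(y_0)^q$ for $f'\in\cO$. So the restriction map $f\otimes f'\mapsto f'(y_0)f$ commutes with $\sigma$. Using Lemma \ref{L4.1}b) again we get $\sigma z_1=z_1$. Thus $K(z_1)\subset L_\sigma$, and both fields have degree $n$ over $K$.

b) By a), such a root exists if and only if $L_\sigma$ has an unramified place of degree one over $b$. The covering $Y\to\mathbb P^1$ is Galois. So this means that $b$ is unramified and $F_\sigma$ has a fixed point over $b$.
\end{proof}

\subsection{The proof of Theorem \ref{T1.1}}
The algorithm consists of the following steps.
\medskip

1) Find a non-zero solution of \eqref{E3.1} and form $V$.

2) Find the least $d$ for which \eqref{E4.1} has a non-zero solution and form $P$.

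3) For each regular $a$, find the set $S_a$ of all $b\in k$ such that $P(x,a,Z)$ has a root in $k((x-b))$.

4) Replace the values of $w$ on each $S_a$ by the value which is most frequent there. Return the new table, the sets $S_a$ and the polynomials $P(x,a,Z)$.
\medskip

Steps 1) and 2) succeed by Propositions \ref{P3.1} and \ref{P4.2}. By Proposition \ref{P4.3}, each $S_a$ is the set of all unramified points with a given Frobenius class, and $P(x,a,Z)$ defines the corresponding field $L_\sigma$. By Lemma \ref{L1.2}, every class occurs at no fewer than $64s$ points. As $64s>M$, one of these points is regular, so the class is found. As $64s>2|\cB|$, the most frequent value of $w$ on these points is the value of $\varphi$. This proves that the output is correct.

Consider the running time. Step 1) is linear algebra over $k$ of size $q^{O(1)}$. In step 2) the size of the matrix and the degrees of its entries in $x$ are $q^{O(1)}$. Fraction-free elimination gives $P$ in polynomial time, with $\deg_xP=q^{O(1)}$.

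In step 3) put $t=x-b$. After rescaling $Z$, we must decide whether a monic separable $Q\in k[t][Z]$ of degree $n$ has a root in $k[[t]]$. For $i=0,1,\dots$, list the polynomials $r\in k[t]$ of degree $<i$ such that the disc $|Z-r|\le|t|^i$ contains a root of $Q$ in an algebraic closure of $k((t))$. The number of roots in this disc is easy to find: divide $Q(r+t^iZ)$ by the largest possible power of $t$, reduce modulo $t$ and take the degree. Each list has at most $n$ members, and the next list is obtained by testing at most $nq$ candidates. Once $i$ exceeds the order of the discriminant of $Q$, each listed disc contains exactly one root. This root is fixed by the Galois group, so it lies in $k[[t]]$. Thus $Q$ has a root in $k[[t]]$ if and only if this last list is non-empty.

Hence all steps are polynomial, and Theorem \ref{T1.1} is proved. \qed

\section{Applications}\label{S5}

\subsection{Bauer's theorem}
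Over a fixed small field of constants the role of $k$ is played by the primes of one logarithmic degree.

\begin{Cor}
Let $k_0$ be a finite field. Let $L_0/k_0(x)$ be a Galois extension of degree $n$ and genus $g$, with field of constants $k_0$. Let $k/k_0$ be an extension of degree $m$ such that $q\ge2^{30}n^4(g+n)^2$. Given $n$ and the list of monic irreducible polynomials of degree $m$ which split completely in $L_0$, a polynomial algorithm finds an equation of $L_0k$ over $K$. For the least such $m$ its running time is polynomial in $|k_0|$, $n$ and $g$.
\end{Cor}

\begin{proof}
Take $L=L_0k$ and $N=n$. Restriction identifies $\Sigma$ with $\Gal(L/K)$, and $L_\sigma=L$ for $\sigma=1$. The indicator function $\varphi$ of this element is a faithful colouring. Let $w$ be the indicator function of the set of roots of the listed polynomials. Errors occur only in proper subfields of $k$ containing $k_0$. So there are at most $2\sqrt q\le\eps q/n^3$ of them. Apply Theorem \ref{T1.1}b) and take the part on which the corrected table equals $1$.
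\end{proof}

\subsection{Galois representations}
Let $\Lambda$ be a finite field and let $\rho:\Gal(K_{sep}/K)\to\mathrm{GL}(W)$ be a continuous representation on $W=\Lambda^r$. Let $L$ be the field cut out by $\rho$. Denote by $I_{v,i}$ the lower ramification groups of $L/K$ at a place $v$. The degree of the Artin conductor of $\rho$ is
$$\mathfrak f=\sum_v\deg v\sum_{i\ge0}\frac{|I_{v,i}|}{|I_{v,0}|}\operatorname{codim}W^{I_{v,i}} .$$

\begin{Cor}
Suppose that $W$ is an absolutely irreducible $G$-module. Let $N=|\Lambda|^{r^2}$ and $N^2(\mathfrak f+1)\le\eps\sqrt q$. Given the traces of $\rho(\Fr_a)$, $a\in k$, with at most $\eps q/N^3$ errors, a polynomial algorithm finds an equation of the covering $Y\to\mathbb P^1$.
\end{Cor}

\begin{proof}
The exponent of the different at a point over $v$ is $\sum_{i\ge 0}(|I_{v,i}|-1)$. So $\deg R\le n\mathfrak f$ and $1+g/n\le\mathfrak f+1$. By Burnside's theorem, $\rho(\Sigma)$ spans $\operatorname{End}W$. If $\tau\in G$ and $\operatorname{tr}\rho(\tau\sigma)=\operatorname{tr}\rho(\sigma)$ for all $\sigma\in\Sigma$, it follows that $\rho(\tau)=1$. So the trace is a faithful colouring, and Theorem \ref{T1.1}b) applies.
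\end{proof}

\begin{remark}
Suppose that $\rho$ is the restriction to $K$ of a reduction of the representation attached in \cite{La} to a cusp form over $k_0(x)$. Then the above table is determined by the Hecke eigenvalues at the places of degree dividing $[k:k_0]$. So, for fixed $r$, the covering is computed from these eigenvalues in time polynomial in $|k_0|$, $|\Lambda|$ and $\mathfrak f$.
\end{remark}

\subsection{Families of elliptic curves}
By varying $\Lambda$ one can also correct traces with infinite monodromy.

\begin{Cor}
There is an absolute $\eps_1>0$ with the following property. Let $\gcd(q,6)=1$, and let $E$ be an unknown elliptic curve $v^2=u^3+\alpha u+\beta$ over $K$, where $\alpha,\beta\in k[x]$ have degree at most $d$ and $1\le d\le\eps_1\sqrt q/(\log q)^6$. Suppose the numbers $|E_a(k)|$, $a\in k$, are given with at most $\eps_1q/(\log q)^9$ errors. Then a polynomial algorithm finds $|E_a(k)|$ for every $a$ at which the fibre $E_a$ is smooth.
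\end{Cor}

\begin{proof}
For a prime $\ell\nmid q$, let $L=K(E[\ell])$. Then $G\subset\mathrm{SL}_2(\mathbb F_\ell)$, so we can take $N=\ell^3$. The covering is tame and has at most $3d+1$ branch points, so $1+g/n\le3d$. If $E_a$ is smooth then $|E_a(k)|\bmod\ell$ is the value at $\Fr_a$ of the colouring $\sigma\mapsto\det(1-\sigma\,|\,E[\ell])$. The singular fibres add at most $3d$ errors.

Choose an absolute constant $C$ such that the product of the primes $\ell\le C\log q$, $\ell\nmid q$, exceeds $4\sqrt q+1$. If $\eps_1$ is small enough then Theorem \ref{T1.1}a) applies for all these $\ell$. The Hasse bound and the Chinese remainder theorem give $|E_a(k)|$.
\end{proof}

\subsection{Value sets}

\begin{Cor}
Let $f\in k[t]$ have degree $d\ge2$, where $f'\ne0$ and $d\,(d!)^2\le\eps\sqrt q$. Suppose we are given $d$ and a set which differs from $f(k)$ in at most $\eps q/(d!)^3$ elements. Then a polynomial algorithm finds $f(k)$ outside the critical values of $f$. If the geometric monodromy group of $f$ is $S_d$, it also finds an equation of the Galois closure of $f:\mathbb P^1\to\mathbb P^1$ over $\bar k$.
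\end{Cor}

\begin{proof}
Let $L$ be the splitting field of $f(t)-x$ and let $N=d!$. The field $L$ is the compositum of $d$ rational fields of degree $d$ over $K$, each with different of degree $2d-2$. The different of a compositum divides the product of the differents. So $\deg R\le n(2d-2)$ and $1+g/n\le d$.

Colour $\sigma\in\Sigma$ according to whether it fixes a root of $f(t)-x$. If $a$ is not a critical value then the colour of $\Fr_a$ says whether $a\in f(k)$. For $G=S_d$ this colouring is faithful, since every non-trivial normal subgroup of $S_d$ contains an element without fixed points. Both statements now follow from Theorem \ref{T1.1}.
\end{proof}

\end{document}
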